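\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defi}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Exponential convergence of random Steiner symmetrizations\\ and Klartag's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast Steiner symmetrizations in independent random directions bring a subset of $\R^d$ to a ball. One uniform symmetrization is shown to contract the mean excess moment of inertia by the sharp factor $(d-1)/d$. This gives almost sure exponential convergence, without convexity. For convex bodies and uniform directions, the Hausdorff distance decays like $e^{-cn/d}$ with an absolute constant $c$. We deduce that $Cd\log(1/\eps)$ symmetrizations bring any convex body $\eps$-close to a ball, as conjectured by Klartag. For convex bodies, exponential convergence extends to every law of directions with a spectral gap, and in particular to every law which is not singular.
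\end{abstract}

\section{Introduction}

Let $A$ be a subset of $\R^d$, $d\geq2$, and let $u$ be a unit vector. Replacing the section of $A$ by each line parallel to $u$ with a segment of the same length centered on $u^\perp$ produces the \textit{Steiner symmetral} $S_uA$. This operation preserves volume, and suitable iterations of it converge to a ball, a fact on which many proofs of geometric inequalities rest. The subject of this paper is the speed of this convergence.

Consider first directions which may be adapted to a given convex body. Klartag and Milman \cite{KM} proved that $3d$ symmetrizations suffice to reach a bounded distance from the ball. Klartag \cite{K} showed that $Cd^4\log^2(1/\eps)$ of them suffice to reach Hausdorff distance $\eps$, and he conjectured that $Cd\log(1/\eps)$ are enough. His proof compares Steiner symmetrization with Minkowski symmetrization, which acts linearly on support functions. A direct approach, giving a bound polynomial in $1/\eps$, is due to Florentin and Segal \cite{FS}. Lower bounds were obtained by Bianchi and Gronchi \cite{BG}.

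For uniform random directions, almost sure convergence goes back to Mani-Levitska \cite{ML}, and Vol\v{c}i\v{c} \cite{V} proved it for measurable sets. Recent qualitative results can be found in \cite{KS,U}. Building on Klartag's method, Coupier and Davydov \cite{CD} obtained the almost sure rate $e^{-c\sqrt n}$ for convex bodies, when the directions are independent with densities bounded by some $\alpha<d/(d-1)$. Without convexity, Burchard and Fortier \cite{BF} obtained power-law rates. Both papers ask whether the convergence is exponential, and what happens for non-convex sets. To our knowledge, the bounds of \cite{BF,CD,K} have not been improved.

Our first result (Theorem \ref{thm:exp}) answers these two questions. Under the hypothesis of \cite{CD} on the directions, the convergence is exponential for every set with a finite moment of inertia. It comes from a sharp contraction inequality (Proposition \ref{prop:inertia}).

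That inequality alone would only give a bound of order $d^2\log(1/\eps)$ in Klartag's problem, because a power $1/d$ is lost in passing to the Hausdorff distance. Our second result (Theorem \ref{thm:uniform}) removes this loss. For uniform directions the Hausdorff distance decays like $e^{-cn/d}$, which is optimal up to the absolute constant $c$. Klartag's conjecture follows (Theorem \ref{thm:klartag}). The main point is that the part of a body lying outside a ball shrinks faster when it is seen from the origin under a small solid angle, and likewise for the part missing inside a ball (Proposition \ref{prop:FK}).

Our third result (Theorem \ref{thm:general}) removes the restriction $\alpha<d/(d-1)$ for convex bodies. We determine exactly the laws of directions under which the excess moment of inertia contracts: they are the laws whose reflections have a spectral gap on the sphere.

Section \ref{sect:def} gathers definitions and basic properties. Sections \ref{sect:exp}, \ref{sect:uniform} and \ref{sect:general} treat the three results in turn. Section \ref{sect:open} lists what remains open, and the Appendix compares the distances we use.

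\section{Steiner symmetrization and radial weights}\label{sect:def}

Let $D$ be the closed unit ball, $\kappa_d$ its volume, and $\lambda$ the Lebesgue measure \textit{normalized by} $\lambda(D)=1$. Let $\sigma$ be the uniform probability measure on $\Sp$ and $\pi_u$ the reflection in $u^\perp$. We write $d_H$ for the Hausdorff distance and $d_N(A,B)=\lambda(A\triangle B)$ for the Nikod\'ym distance. The letters $c,C$ denote positive constants which may change from line to line. They are absolute unless otherwise stated.

\begin{defi}
Let $A$ be a Borel set of finite measure and $u\in\Sp$. For $y\in u^\perp$, let $\ell_u(y)$ be the length of $A\cap(y+\R u)$. Then
$$S_uA=\{y+tu:\ y\in u^\perp,\ |t|<\ell_u(y)/2\}.$$
If $A$ is a convex body, we take the closure of this set. Given random directions $U_1,U_2,\dots$, we put $S_nA=S_{U_n}\cdots S_{U_1}A$.
\end{defi}

The map $S_u$ preserves volume, inclusion and convexity, commutes with dilations, and fixes centered balls. We therefore state our results for $\lambda(A)=1$. The moment of inertia of such a set and its \textit{excess} are
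$$I(A)=\int_A|x|^2d\lambda,\qquad \Ex(A)=I(A)-I(D)=\int_{A\triangle D}\big||x|^2-1\big|\,d\lambda .$$

\begin{lem}\label{lem:line}
Let $E\subset\R$ have finite length $2b$, and let $N(E)$ be the set of $t>0$ such that exactly one of $t,-t$ belongs to $E$. For every nondecreasing $\psi:[0,\infty)\to[0,\infty)$,
$$\int_E\psi(|t|)\,dt-2\int_0^b\psi(t)\,dt\ \geq\ \int_{N(E)}|\psi(t)-\psi(b)|\,dt .$$
\end{lem}

\begin{proof}
The function $\chi(t)=\one_E(t)+\one_E(-t)-2\cdot\one_{[0,b]}(t)$ has zero integral on $[0,\infty)$. So the left-hand side equals $\int_0^\infty(\psi(t)-\psi(b))\chi(t)\,dt$. This integrand is nonnegative, and $|\chi|=1$ on $N(E)$.
\end{proof}

Hence $S_u$ does not increase $\Ex$. Nor does it increase the functionals
$$J^+_{p,r}(A)=\int_A(|x|^p-r^p)_+\,d\lambda,\qquad J^-_r(A)=\int_{A^c}(r^2-|x|^2)_+\,d\lambda\qquad(p\geq2,\ r\geq0).$$

Let now $A$ be a convex body with $0$ in its interior. Denote by $g_A$ its gauge restricted to $\Sp$, and put $v_A=g_A^{-d}$. Thus $v_A$ is the $d$-th power of the radial function, $\int v_A\,d\sigma=\lambda(A)$ and $d_N(A,D)=\|v_A-1\|_1$. If $A\supset R^{-1}D$, then $g_A$ is $R$-Lipschitz. For $s=r^d$ we set
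\begin{align*}
F_s(A)&=\int(v_A-s)_+^2\,d\sigma=2J^+_{d,r}(A),\\
G_s(A)&=\int(s-v_A)_+^2\,d\sigma=2\int_{A^c}(s-|x|^d)_+\,d\lambda .
\end{align*}
Neither of them increases under $S_u$. For $0<w\leq1$ we have $\frac2d(1-w)\leq1-w^{2/d}\leq\frac2d\log\frac1w$, and $\int_z^1\log\frac1w\,dw\leq(1-z)^2$ for $0<z\leq1$. Polar coordinates then give, for $r>0$,
\begin{equation}\label{JG}
\frac{r^2}{sd}\,G_s(A)\ \leq\ J_r^-(A)\ \leq\ \frac{2r^2}{sd}\,G_s(A).
\end{equation}

\section{Exponential convergence}\label{sect:exp}

\begin{thm}\label{thm:exp}
Let $U_1,U_2,\dots$ be independent, with densities with respect to $\sigma$ bounded by $\alpha<d/(d-1)$, and put $q=\alpha(d-1)/d$. Let $A$ be a Borel set with $\lambda(A)=1$ and $I(A)<\infty$. Then $\E\,\Ex(S_nA)\leq q^n\Ex(A)$ for all $n$, and almost surely
\begin{equation}\label{rateN}
d_N(S_nA,D)=O(q^{n/2}).
\end{equation}
If $A$ is a convex body, then for every $0<a<\frac1{2d}\log\frac1q$, almost surely
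\begin{equation}\label{rateH}
d_H(S_nA,D)\leq e^{-an}\quad\text{for all }n\geq n_0,
\end{equation}
and the smallest such $n_0$ has an exponentially decaying tail.
\end{thm}

\begin{rem}
The hypothesis on the directions is that of the theorem of Coupier and Davydov, whose rate is $e^{-c\sqrt n}$. The range of $a$ in \eqref{rateH} is the one they obtain for Minkowski symmetrizations.
\end{rem}

The moment of inertia was already used in this context by Vol\v{c}i\v{c} \cite{V}. What is new is that its excess contracts.

\begin{prop}\label{prop:inertia}
Let $U$ have law $\sigma$, and let $A$ be a Borel set with $\lambda(A)=1$ and $I(A)<\infty$. Then
$$\E\,\Ex(S_UA)\leq\frac{d-1}{d}\,\Ex(A).$$
Equality holds for every translate of $D$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Since $\Ex\geq0$, Proposition \ref{prop:inertia} and the bound on the densities show that $q^{-n}\Ex(S_nA)$ is a nonnegative supermartingale. It is therefore almost surely bounded, and Lemma \ref{lem:metrics}(i) gives \eqref{rateN}. For $q<q'<1$, Markov's inequality gives
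$$\P\big(\exists n\geq m:\ \Ex(S_nA)>q'^{\,n}\big)\leq\Ex(A)\sum_{n\geq m}(q/q')^n .$$
If $A\subset RD$ is convex, then $d_H(S_nA,D)\leq2R\,(4d\,\Ex(S_nA))^{1/(2d)}$ by Lemma \ref{lem:metrics}(i) and (ii). It remains to choose $q'<e^{-2da}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inertia}]
Integration along the lines parallel to $u$ gives
$$I(S_uA)=\int_A\big(|x|^2-\langle x,u\rangle^2\big)\,d\lambda+\frac1{12\kappa_d}\int_{u^\perp}\ell_u(y)^3\,dy .$$
Averaging over $u$, we get
\begin{equation}\label{identity}
\E\,I(S_UA)=\frac{d-1}d\,I(A)+\frac{Q(A)}{12\kappa_d},\qquad Q(A)=\int_{\Sp}\int_{u^\perp}\ell_u(y)^3\,dy\,d\sigma(u).
\end{equation}
Subtract from \eqref{identity} the same identity for $D$. We see that the proposition amounts to $Q(A)\leq Q(D)$, with equality for translates of $D$ because $Q$ is translation invariant.

This inequality is known: see \cite[Section 8.6]{SW} for convex bodies and \cite{Ch} for the rearrangement argument, which we recall. Write
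$$\int_{u^\perp}\ell_u^3=\int_{\R^d}\int_\R\int_\R\one_A(x)\one_A(x+su)\one_A(x+tu)\,dt\,ds\,dx,$$
and substitute $t=\tau s$, then $z=su$. This yields
$$Q(A)=\frac2{d\kappa_d}\int_\R\iint\one_A(x)\one_A(x+z)\one_A(x+\tau z)\,|z|^{2-d}\,dx\,dz\,d\tau .$$
The Brascamp--Lieb--Luttinger inequality \cite{BLL} states that $\iint\prod_jf_j(a_jx+b_jz)\,dx\,dz$, with $a_j,b_j\in\R$, does not decrease when the nonnegative functions $f_j$ on $\R^d$ are replaced by their symmetric decreasing rearrangements. The function $|z|^{2-d}$ is symmetric decreasing (for $d=2$, an increasing limit of indicators of centered balls). Applying the inequality for each $\tau$ gives $Q(A)\leq Q(D)$.
\end{proof}

\section{Uniform directions}\label{sect:uniform}

In this section, $U,U_1,U_2,\dots$ are independent with law $\sigma$.

\subsection{Rate of convergence}

\begin{thm}\label{thm:uniform}
There are absolute constants $c,C>0$ with the following property. Let $R\geq2$, and let $A$ be a convex body with $\lambda(A)=1$ and $R^{-1}D\subset A\subset RD$. Then for all $n\geq0$ and $0<\eps\leq1/2$,
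\begin{equation}\label{tail}
\P\big(d_H(S_nA,D)>\eps\big)\leq(R/\eps)^C\,e^{-cn/d}.
\end{equation}
If we only assume $A\subset RD$, the same holds with $dR$ in place of $R$. In particular there is an absolute $c'>0$ such that, for every convex body with $\lambda(A)=1$, almost surely $d_H(S_nA,D)\leq e^{-c'n/d}$ for large $n$.
\end{thm}

\begin{thm}[Klartag's conjecture]\label{thm:klartag}
Let $A\subset\R^d$ be a convex body with $\lambda(A)=1$, and let $0<\eps\leq1/2$. There exist at most $Cd\log(1/\eps)$ Steiner symmetrizations which transform $A$ into a body $A'$ with
$$(1-\eps)D\subset A'\subset(1+\eps)D .$$
Here $C$ is an absolute constant.
\end{thm}

\begin{rem}
The rate in Theorem \ref{thm:uniform} is optimal up to the value of $c'$. If $A=D+z$ with $z\neq0$, then $S_nA=D+z_n$, where $z_n$ is the projection of $z_{n-1}$ onto $U_n^\perp$. So $\log d_H(S_nA,D)$ is a random walk with drift $\frac12\E\log(1-\langle U,e_1\rangle^2)\geq-C/d$.
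\end{rem}

\begin{rem}\label{rem:opt}
Theorem \ref{thm:klartag} is optimal in the sense considered in \cite{K} for Minkowski symmetrizations: neither factor can be replaced by one of smaller order. Indeed $S_uA\supset A\cap u^\perp$, so a body containing $2D\cap e_1^\perp$ requires $d-1$ steps. In the plane, $n$ steps turn a triangle into a polygon with at most $3\cdot2^n$ vertices, whose distance to $D$ is at least $c4^{-n}$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:klartag}]
By the theorem of Klartag and Milman \cite{KM}, there is an absolute constant $R_0\geq2$ such that $3d$ suitable symmetrizations transform $A$ into a body lying between $R_0^{-1}D$ and $R_0D$. For this body, the right-hand side of \eqref{tail} is at most $1/2$ as soon as $n\geq Cd\log(1/\eps)$. Finally, for a convex body $A'$, the inequality $d_H(A',D)\leq\eps$ is equivalent to the stated inclusions.
\end{proof}

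Theorem \ref{thm:uniform} rests on the following inequalities of Faber--Krahn type, which are proved in Section \ref{sect:FK}.

\begin{prop}\label{prop:FK}
There is an absolute constant $c_0\in(0,1]$ such that the following holds. Let $A$ be a convex body with $0$ in its interior, let $s=r^d>0$, and let $k\in[1,d]$.
\begin{itemize}
\item[(i)] If $\sigma(v_A>s)\leq e^{-k}$, then $\E\,F_s(S_UA)\leq(1-c_0k/d)\,F_s(A)$.
\item[(ii)] If $\sigma(v_A<s)\leq e^{-k}$, then $\E\,J_r^-(S_UA)\leq(1-c_0k/d)\,J_r^-(A)$.
\end{itemize}
\end{prop}

We shall combine these inequalities through an iteration on levels in the manner of De Giorgi. Call a class of convex bodies of volume $1$ \textit{stable} if every $S_u$ maps it into itself. Upper bounds on $F_s$, $G_s$ or $\Ex$ are stable conditions, and so are inclusions between centered balls. We say that passing from a stable class $\mathcal C$ to a stable class $\mathcal C'$ \textit{costs at most} $K$ if, for every $B\in\mathcal C$, the time $T=\inf\{n:S_nB\in\mathcal C'\}$ satisfies
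$$\E\,e^{c_0T/(2d)}\leq e^K .$$
By the strong Markov property, the costs of successive passages add up.

\begin{lem}\label{lem:cost}
Let $\mathcal C$ be a stable class and $k\in[1,d]$. Assume one of the following:
\begin{itemize}
\item $\Phi=F_s$, and $\sigma(v_B>s)\leq e^{-k}$ for all $B\in\mathcal C$;
\item $\Phi=G_s$, and $\sigma(v_B<s)\leq e^{-k}$ for all $B\in\mathcal C$;
\item $\Phi=\Ex$ and $k=1$.
\end{itemize}
If $\Phi\leq Ma$ on $\mathcal C$, with $M\geq1$ and $a>0$, then passing from $\mathcal C$ to $\mathcal C\cap\{\Phi\leq a\}$ costs at most $2+k^{-1}\log M$.
\end{lem}

\begin{proof}
Propositions \ref{prop:inertia} and \ref{prop:FK}, together with \eqref{JG}, give $\E\,\Phi(S_nB)\leq2Ma\,e^{-c_0kn/d}$. Put $\gamma=c_0/(2d)\leq1/4$. Then
$$\P(T>n)\leq\min(1,2Me^{-2\gamma kn})\leq(2M)^{1/k}e^{-2\gamma n}.$$
Hence $\E\,e^{\gamma T}=1+(e^\gamma-1)\sum_{n\geq0}e^{\gamma n}\P(T>n)\leq1+e^\gamma(2M)^{1/k}\leq6M^{1/k}$.
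\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Let $\delta=(\eps/(C_1R))^2$, where $C_1$ is a large absolute constant chosen in Step 4. Put
$$m=\lceil\log_2(1/\delta)\rceil,\qquad k_0=\max(1,\delta d),\qquad k_j=\min(2^jk_0,d),$$
so that $k_m=d$. We start from the class of bodies of volume $1$ lying between $R^{-1}D$ and $RD$, and we shrink it by successive applications of Lemma \ref{lem:cost}. Each condition, once reached, holds forever. We write $v,g$ for $v_B,g_B$, where $B$ is any body of the current class. Note that $\int v\,d\sigma=1$ and that $g$ is $R$-Lipschitz.

\medskip\noindent\textit{Step 1. We reach $\|v\|_2\leq e^{2k_0}$ at cost $C\log(1/\delta)$.}
By Markov's inequality, $\sigma(v>e^k)\leq e^{-k}$ for every $k$. Moreover, for $k\geq1$, the condition $F_{e^k}\leq1$ implies $\|v\|_2\leq e^k+1\leq e^{2k}$. Initially $F_{e^d}\leq\|v\|_2^2\leq R^d$. Lemma \ref{lem:cost} with $k=d$ thus leads to $\|v\|_2\leq e^{2k_m}$ at cost $2+\log R$. Suppose now that $\|v\|_2\leq e^{2k_{j+1}}$. Then $F_{e^{k_j}}\leq e^{8k_j}$, and Lemma \ref{lem:cost} with $k=k_j$ leads to $\|v\|_2\leq e^{2k_j}$ at cost $10$. We do this for $j=m-1,\dots,0$.

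\medskip\noindent\textit{Step 2. At a further cost $C\log(1/\delta)$, we reach a class on which
\begin{equation}\label{start}
\sigma(v>s^+)\leq e^{-k_0}\quad\text{and}\quad\sigma(v<s^-)\leq e^{-k_0},
\end{equation}
for some fixed levels $0<s^-\leq1\leq s^+$ with $|(s^\pm)^{1/d}-1|\leq CR\sqrt\delta$.}

Suppose first that $\delta d\leq1$, so that $k_0=1$. Since $\Ex\leq R^2$ and $d,R\leq1/\delta$, we reach $\Ex\leq\delta^2/(4e^2d)$ at cost $C\log(1/\delta)$. Then $\|v-1\|_1\leq\delta/e$ by Lemma \ref{lem:metrics}(i), and \eqref{start} holds with $s^\pm=1\pm\delta$.

Suppose now that $\delta d>1$, so that $k_0=\delta d$. No further symmetrization is needed. We take $s^+=e^{k_0}$ and use Markov's inequality. Next, the Cauchy--Schwarz inequality gives $1\leq\frac12+\|v\|_2\,\sigma(v\geq\frac12)^{1/2}$. Since $2^{1/d}\leq1+\delta$, Step 1 shows that
$$\sigma(g\leq1+\delta)\geq\sigma(v\geq1/2)\geq\tfrac14e^{-4k_0}.$$
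By L\'evy's concentration inequality \cite{L2}, an $R$-Lipschitz function $g$ on $\Sp$ satisfies $\sigma(g\leq a)\,\sigma(g\geq a+Rt)\leq Ce^{-cdt^2}$ for all $a\in\R$ and $t>0$. We take $a=1+\delta$ and $t=C_2\sqrt\delta$, so that $dt^2=C_2^2k_0$. For a large absolute $C_2$, we obtain \eqref{start} with $s^-=(1+\delta+C_2R\sqrt\delta)^{-d}$.

\medskip\noindent\textit{Step 3. Put $s_j^\pm=(1\pm j\delta)s^\pm$. At a further cost $C\log(1/\delta)$, we reach a class on which
\begin{equation}\label{end}
\sigma(v>s^+_{m+1})\leq(\delta/4)^d\quad\text{and}\quad\sigma(v<s^-_{m+1})\leq(\delta/4)^d .
\end{equation}}
Since $\delta$ is small, $(m+1)\delta\leq\sqrt\delta$ and all these levels are positive. For $0\leq j\leq m-1$, consider the stable condition
$$(P_j)\qquad F_{s_j^+}\leq(\delta s^+)^2e^{-k_{j+1}}.$$
We have $F_{s^+}\leq e^{4k_0}$ by Step 1. By \eqref{start} and Lemma \ref{lem:cost} with $k=k_0$, we reach $(P_0)$ at cost $8+2\log(1/\delta)$.

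If $(P_j)$ holds, Chebyshev's inequality gives $\sigma(v>s_{j+1}^+)\leq e^{-k_{j+1}}$. Moreover $F_{s_{j+1}^+}\leq F_{s_j^+}$. For $j\leq m-2$, Lemma \ref{lem:cost} with $k=k_{j+1}$ and $M=e^{k_{j+1}}$ therefore leads to $(P_{j+1})$ at cost $3$. From $(P_{m-1})$, the same lemma with $k=d$ leads to $F_{s_m^+}\leq(\delta s^+)^2(\delta/4)^d$ at cost $2+\log(4/\delta)$. Chebyshev's inequality then gives the first half of \eqref{end}.

The second half is obtained in the same way from the conditions $G_{s_j^-}\leq(\delta s^-)^2e^{-k_{j+1}}$, starting from the trivial bound $G_{s^-}\leq(s^-)^2$.

\medskip\noindent\textit{Step 4. Conclusion.}
The sphere can be covered by at most $(3/\delta)^d$ caps of Euclidean radius $\delta$, so each such cap has measure at least $(\delta/3)^d$. By \eqref{end}, every cap meets both $\{v\leq s^+_{m+1}\}$ and $\{v\geq s^-_{m+1}\}$. Since $g$ is $R$-Lipschitz, we have on the whole sphere
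$$(s_{m+1}^+)^{-1/d}-R\delta\ \leq\ g\ \leq\ (s_{m+1}^-)^{-1/d}+R\delta .$$
Hence $|g-1|\leq CR\sqrt\delta=C\eps/C_1$, with $C$ independent of $C_1$. For large $C_1$ this implies $(1-\eps)D\subset B\subset(1+\eps)D$. The total cost is at most $C\log(R/\eps)$, and Markov's inequality gives \eqref{tail} with $c=c_0/2$.

If we only know that $A\subset RD$, we first reach $\Ex\leq1/(16d)$, at cost $2+\log(16dR^2)$. By Lemma \ref{lem:metrics}(i) and (iii), the body then contains $(4\sqrt d)^{-1}D$, and we continue as above with $4\sqrt d\,R$ in place of $R$. The last assertion of the theorem follows from the Borel--Cantelli lemma, on taking $\eps=e^{-c'n/d}$ with $c'=c/(2C)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:FK}}\label{sect:FK}

The proof follows the pattern of Cheeger's inequality. Lemmas \ref{lem:outer} and \ref{lem:inner} bound the asymmetry of $A$ under $\pi_u$ by the gain produced by $S_u$. Lemma \ref{lem:iso} shows that, on average over $u$, small subsets of the sphere are quite asymmetric. In the first two lemmas, $A$ is a bounded Borel set and $u\in\Sp$.

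\begin{lem}\label{lem:outer}
Let $p\geq2$, $r\geq0$, $0<\beta\leq1$ and $0<\eta\leq\beta/5$. Put $J=J^+_{p,r}$ and
$$O_u=\{x:\ |x|>r,\ \ p\langle x,u\rangle^2|x|^{p-2}\geq\beta(|x|^p-r^p)\}.$$
Then
$$\int_{(A\setminus\pi_uA)\cap O_u}(|x|^p-r^p)\,d\lambda\ \leq\ \frac{J(A)-J(S_uA)}\eta+\frac{10\eta}\beta\,J(A).$$
\end{lem}

\begin{proof}
It suffices to argue on each line $y+\R u$, $y\in u^\perp$. Let $E=\{t:y+tu\in A\}$ have length $2b$, and let $\psi(t)=((|y|^2+t^2)^{p/2}-r^p)_+$ for $t\geq0$. The function $\psi$ is convex and nondecreasing. Where it is positive,
\begin{equation}\label{mono}
\frac{\psi'(t)}{t\psi(t)}=\frac{p}{(|y|^2+t^2)\big(1-r^p(|y|^2+t^2)^{-p/2}\big)}\quad\text{is nonincreasing.}
\end{equation}
The line contributes $\int_{N(E)\cap Z}\psi$ to the left-hand side, where $Z=\{t>0:t\psi'(t)\geq\beta\psi(t)>0\}$. Let
$$M=\{t\in Z:\ |\psi(t)-\psi(b)|\leq\eta\psi(t)\}.$$
By Lemma \ref{lem:line}, the integral of $\psi$ over $(N(E)\cap Z)\setminus M$ is at most $1/\eta$ times the gain on this line. Put $j=2\int_0^b\psi$, which is at most $\int_E\psi(|t|)\,dt$. It remains to show that $\int_M\psi\leq10\eta j/\beta$.

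Fix $t\in M$ and put $L=\beta\psi(t)/\psi'(t)$, so that $L\leq t$. We claim that $b\geq t-L/2$. We may assume $b<t$. Since $\psi(b)\geq(1-\eta)\psi(t)>0$, \eqref{mono} gives
$$\frac\beta4\geq\log\frac1{1-\eta}\geq\log\frac{\psi(t)}{\psi(b)}\geq\frac\beta{Lt}\cdot\frac{t^2-b^2}2\geq\frac{\beta(t-b)}{2L},$$
which proves the claim. By convexity, $\psi(z)\geq\psi(t)(1-(t-z)/L)$ for $z\in[t-L,t]$. Therefore
$$j\geq2\int_{t-L}^{t-L/2}\psi\geq\frac{L\psi(t)}4,\qquad\text{that is,}\qquad\psi(t)\leq\frac{4j}\beta\,\frac{\psi'(t)}{\psi(t)} .$$
On $M$, the function $\log\psi$ takes its values in an interval of length $\log\frac{1+\eta}{1-\eta}\leq\frac52\eta$. Integrating the last inequality over $M$ completes the proof.
\end{proof}

\begin{lem}\label{lem:inner}
Let $r>0$, $0<\beta\leq1/2$ and $0<\eta\leq1/4$. Put $J=J_r^-$ and
$$V_u=\{x:\ |x|<r,\ \ \langle x,u\rangle^2\geq\beta^2(r^2-|x|^2+\langle x,u\rangle^2)\}.$$
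Then
$$\int_{(\pi_uA\setminus A)\cap V_u}(r^2-|x|^2)\,d\lambda\ \leq\ \frac{J(A)-J(S_uA)}\eta+\frac{4\eta}\beta\,J(A).$$
The same holds with $rD$ in place of $V_u$, if $4\eta/\beta$ is replaced by $4\eta/\beta+7\beta$.
\end{lem}

\begin{proof}
Consider a line $y+\R u$ with $a^2:=r^2-|y|^2>0$, where $a>0$. Let $E=\{t\in[-a,a]:y+tu\in A\}$ have length $2b$, and put $\psi(t)=a^2-t^2$ and $w=\psi(b)$. The condition defining $V_u$ reads $\beta a\leq|t|<a$.

The line contributes $j=\int_{[-a,a]\setminus E}\psi$ to $J(A)$, and at most $2\int_b^a\psi$ to $J(S_uA)$. Lemma \ref{lem:line}, applied to the function $t^2$, gives
$$j-2\int_b^a\psi\geq\int_{N(E)}|\psi(t)-w|\,dt .$$
In particular $j\geq2\int_b^a\psi\geq w^2/(2a)$. As in the previous proof, it remains to bound the integral of $\psi$ over $M=\{t\in[0,a]:|\psi(t)-w|\leq\eta\psi(t)\}$.

On $M$ we have $w/(1+\eta)\leq\psi\leq w/(1-\eta)$, and $|\psi'|\geq2\beta a$ on $[\beta a,a]$. Hence
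$$\int_{M\cap[\beta a,a]}\psi\leq\frac{w^2}{4\beta a}\Big(\frac1{(1-\eta)^2}-\frac1{(1+\eta)^2}\Big)\leq\frac{2\eta w^2}{\beta a}\leq\frac{4\eta}\beta\,j .$$
This proves the first assertion. If $M$ meets $[0,\beta a]$, then $w\geq(1-\eta)(1-\beta^2)a^2\geq\frac9{16}a^2$, so $j\geq a^3/7$. In that case $\int_0^{\beta a}\psi\leq\beta a^3\leq7\beta j$, which proves the second one.
\end{proof}

The next proof uses two known ideas: isoperimetry follows from hypercontractivity, as in Ledoux \cite{L1}, and sensitivity to rotations is subadditive, as in Kindler and O'Donnell \cite{KO}.

\begin{lem}\label{lem:iso}
Let $k\in[1,d]$ and let $E\subset\Sp$ be a Borel set with $\sigma(E)\leq e^{-k}$. If $\Theta$ and $U$ are independent with law $\sigma$, then
$$\P\Big(\Theta\in E,\ \pi_U\Theta\notin E,\ \langle\Theta,U\rangle^2\geq\frac1{10d}\Big)\geq c_1\sqrt{k/d}\ \sigma(E),$$
where $c_1\in(0,1]$ is absolute.
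\end{lem}

\begin{proof}
Let $(\Theta,\Xi)$ be a uniformly distributed orthonormal pair, and let $\Theta_t=\Theta\cos t+\Xi\sin t$. Put
$$\omega(t)=\P(\Theta_0\in E,\ \Theta_t\notin E)=\tfrac12\E\,|\one_E(\Theta_0)-\one_E(\Theta_t)| .$$
The process $(\Theta_t)$ is stationary, so $\omega$ is even and subadditive. If a random pair of unit vectors has an $O(d)$-invariant law then, conditionally on its angle being $t$, it has the law of $(\Theta_0,\Theta_t)$. Set $\tau=d^{-1/2}$ and $\omega^*=\sup_{[0,\tau]}\omega$.

We first bound $\omega^*$ from below. Let $X,X'$ be standard Gaussian vectors in $\R^d$ with correlation $\varrho=1-1/k$, and let $\Psi$ be their angle. Nelson's theorem \cite{N} states that $\E\,f(X)f(X')\leq\|f(X)\|_{1+\varrho}^2$ for $f\geq0$. For the indicator of the cone over $E$, the right-hand side is $\sigma(E)^{2/(1+\varrho)}\leq e^{-1/2}\sigma(E)$. Hence
$$\E\,\omega(\Psi)\geq(1-e^{-1/2})\,\sigma(E).$$
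Computing $\P(X_1>0\geq X_1')$ in two ways shows that $\E\Psi=\arccos\varrho\leq2/\sqrt k$. Since $\omega(\Psi)\leq(1+\Psi/\tau)\,\omega^*$ by subadditivity, we get $\omega^*\geq c\sqrt{k/d}\ \sigma(E)$.

Next, for $t\in[0,\tau]$ and $z\in[\tau,2\tau]$ we have $\omega(t)\leq\omega(z+t)+\omega(z)$. Integrating in $z$ gives $\tau\omega^*\leq2\int_\tau^{3\tau}\omega$. The angle between $\Theta$ and $\pi_U\Theta$ is $\Phi=2\arcsin|\langle\Theta,U\rangle|$. Its density on $[0,\pi]$ is proportional to $\cos^{d-2}(\phi/2)$, and is therefore at least $c/\tau$ on $[\tau,3\tau]$. Finally, $\Phi\geq\tau$ implies $\langle\Theta,U\rangle^2\geq\tau^2/\pi^2\geq1/(10d)$. So the probability in the statement is at least $(c/\tau)\int_\tau^{3\tau}\omega\geq c\,\omega^*/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:FK}]
Put $\zeta=c_1\sqrt{k/d}\leq1$.

(i) We use Lemma \ref{lem:outer} with $p=d$ and $\beta=1/10$. Then $O_u$ contains every point $\rho\theta$, $\theta\in\Sp$, with $\rho>r$ and $\langle\theta,u\rangle^2\geq1/(10d)$. For each $\rho>r$, the set $\{\theta:\rho\theta\in A\}$ has measure at most $e^{-k}$. Applying Lemma \ref{lem:iso} to these sets and integrating in $\rho$, we obtain for $J=J^+_{d,r}=F_s/2$
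$$\zeta J(A)\leq\frac{J(A)-\E\,J(S_UA)}\eta+100\,\eta\,J(A).$$
The choice $\eta=\zeta/200$ gives $J(A)-\E\,J(S_UA)\geq\zeta^2J(A)/400$.

(ii) Let $J=J_r^-$ and $E_\rho=\{\theta:\rho\theta\notin A\}$. For $\rho<r$ we have $\sigma(E_\rho)\leq e^{-k}$. In the variable $z=\rho^2/r^2$, the quantity $J(A)$ is proportional to
$$\int_0^1\sigma(E_\rho)\,(1-z)z^{d/2-1}\,dz .$$
The measure $(1-z)z^{d/2-1}dz$ has total mass at most $4/d^2$, and it gives mass at least $1/(4d^2)$ to $[1-1/d,1]$. As $\sigma(E_\rho)$ is nondecreasing in $\rho$, the shell $(1-1/d)r^2\leq|x|^2<r^2$ carries at least $J(A)/16$.

If $x=\rho\theta$ lies in this shell and $\langle\theta,u\rangle^2\geq1/(10d)$, then $r^2-|x|^2\leq2|x|^2/d\leq20\langle x,u\rangle^2$. So $x\in V_u$ for $\beta=1/5$. Lemma \ref{lem:inner}, and Lemma \ref{lem:iso} applied to the sets $E_\rho$, give
$$\frac\zeta{16}\,J(A)\leq\frac{J(A)-\E\,J(S_UA)}\eta+20\,\eta\,J(A).$$
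We conclude by choosing $\eta=\zeta/640$.
\end{proof}

\section{General laws of directions}\label{sect:general}

The dimension is now fixed. For a probability measure $\nu$ on $\Sp$, define the Cheeger constant
$$h(\nu)=\inf_{0<\sigma(E)\leq1/2}\ \frac1{\sigma(E)}\int\sigma(E\setminus\pi_uE)\,d\nu(u).$$
By Cheeger's inequality \cite{LS}, $h(\nu)>0$ means that the operator $f\mapsto\int f\circ\pi_u\,d\nu(u)$ on $L_2(\sigma)$ has a spectral gap. Let also $m(\nu)=\int\min(1,\frac{d\nu}{d\sigma})\,d\sigma$, where $\frac{d\nu}{d\sigma}$ is the density of the absolutely continuous part of $\nu$.

\begin{thm}\label{thm:general}
Let $U_1,U_2,\dots$ be independent, with laws $\nu_k$ such that $h(\nu_k)\geq h_0>0$. Let $A\subset RD$ be a convex body with $\lambda(A)=1$. Then all the conclusions of Theorem \ref{thm:exp} hold for some $q=q(d,R,h_0)<1$.

The hypothesis is satisfied whenever $\inf_km(\nu_k)>0$. This is the case if the densities are bounded by any constant, or if the $U_k$ have a common law which is not singular with respect to $\sigma$.
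\end{thm}

\begin{rem}
For $d\geq3$, some finitely supported laws qualify. By theorems of Margulis, Sullivan and Drinfeld (see \cite{Lu}), there are finitely many rotations $\gamma_i$ and a constant $c(d)>0$ with $\max_i\sigma(E\setminus\gamma_iE)\geq c(d)\,\sigma(E)$ whenever $\sigma(E)\leq1/2$. It suffices to write each $\gamma_i$ as a product of reflections and to let $\nu$ charge their directions. Klain \cite{Kl} proved convergence, without a rate, for any finite set of directions.
\end{rem}

\begin{rem}
Independence is not essential in Theorems \ref{thm:exp} and \ref{thm:general}. The proofs only require the conditional law of each direction, given the previous ones, to satisfy the hypothesis.
\end{rem}

Theorem \ref{thm:general} follows from the next two statements, exactly as Theorem \ref{thm:exp} follows from Proposition \ref{prop:inertia}. The first one also shows that the spectral gap is necessary for contraction.

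\begin{prop}\label{prop:gap}
Let $R>1$ and let $U$ have law $\nu$. The following are equivalent:
\begin{itemize}
\item[(i)] $h(\nu)>0$;
\item[(ii)] there is $q<1$ such that $\E\,\Ex(S_UA)\leq q\,\Ex(A)$ for all convex bodies $A\subset RD$ with $\lambda(A)=1$.
\end{itemize}
In (ii), $q$ can be chosen to depend only on $d$, $R$ and a positive lower bound for $h(\nu)$.
\end{prop}

\begin{lem}\label{lem:nonsing}
There is $c(d)>0$ such that $h(\nu)\geq c(d)\,m(\nu)^2$ for every $\nu$.
\end{lem}

For $0\leq r\leq R$, put $W(x)=\big||x|^2-r^2\big|$ and
$$\Gamma(A)=\int_{A\triangle rD}W\,d\lambda=J^+_{2,r}(A)+J^-_r(A).$$
When $\lambda(A)=1$, we have $\Gamma(A)=\Ex(A)+\Gamma(D)\geq\Ex(A)$. The points close to $u^\perp$ escape Lemma \ref{lem:outer}, and we use convexity to control them.

\begin{lem}\label{lem:equator}
Let $A\subset RD$ be a convex body with $\lambda(A)=1$. Let $u\in\Sp$, $0<\beta\leq1$ and $B=\{x\in A:2\langle x,u\rangle^2<\beta(|x|^2-r^2)\}$. Then
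$$\int_BW\,d\lambda\leq C(d,R)\sqrt\beta\ \Gamma(A).$$
\end{lem}

\begin{proof}
The admissible pairs $(A,r)$ form a compact set, on which $\Gamma$ is continuous and vanishes only at $(D,1)$. So there is $\Gamma_0(d,R)>0$ such that $\Gamma(A)\leq\Gamma_0$ implies $\frac12rD\subset A\subset\frac32rD$. If $\Gamma(A)>\Gamma_0$, the lemma holds because $B\subset RD\cap\{|\langle x,u\rangle|\leq R\sqrt\beta\}$. Otherwise we rescale so that $r=1$ and $\frac12D\subset A\subset\frac32D$.

Decompose $\R^d$ into the half-planes $\{y\xi+tu:y>0,\ t\in\R\}$, with $\xi\in\Sp\cap u^\perp$. The Jacobian $y^{d-2}$ is bounded above and below on all the regions considered here. In one half-plane, $S_uA$ is given by $y\leq1+\eps$ and $|t|\leq b(y)$, where $b$ is concave and $\eps\leq1/2$. The points of $B$ satisfy $y\leq1+\eps$ and $t^2<\beta(y^2-1)$. So there are none unless $\eps>0$, and then they satisfy $1<y\leq1+\eps$, $t^2\leq3\beta\eps$ and $W\leq5\eps$. The integral of $W$ over this section of $B$ is thus at most $C\sqrt\beta\,\eps^{5/2}$.

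We now show that the integral of $W$ over the section of $(S_uA)\triangle D$ is at least $c\,\eps^{5/2}$. If $b(1)\geq\sqrt\eps/4$, then by concavity $S_uA$ contains the rectangle
$$[1+\eps/4,\,1+\eps/2]\times[0,\sqrt\eps/8],$$
on which $|x|^2-1\geq\eps/2$. If $b(1)<\sqrt\eps/4$, then by concavity $b\leq2b(1)<\sqrt\eps/2$ on $[1-\eps,1]$. So $S_uA$ misses the rectangle
$$[1-\eps,\,1-3\eps/4]\times[\sqrt\eps/2,\,3\sqrt\eps/4],$$
on which $1-|x|^2\geq3\eps/16$. The claim follows in both cases. We integrate over $\xi$ and use $\Gamma(S_uA)\leq\Gamma(A)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Assume (i), and put $E_\rho=\{\theta:\rho\theta\in A\}$. There is $r\in[0,R]$ such that $\sigma(E_\rho)\geq1/2$ for $0<\rho<r$ and $\sigma(E_\rho)\leq1/2$ for $\rho>r$. Indeed, if $0\in A$ then $\sigma(E_\rho)$ is nonincreasing, and if $0\notin A$ then $r=0$ is suitable. Since $\sigma(E\setminus\pi_uE)=\sigma(E^c\setminus\pi_uE^c)$, the definition of $h(\nu)$ gives, after integration in $\rho$,
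$$h(\nu)\,\Gamma(A)\leq\E\int_{A\setminus\pi_UA}W\,d\lambda .$$
Let $\beta\leq1/2$ and $\eta=\beta^2/5$. Outside $rD$ we use Lemma \ref{lem:outer} with $p=2$, together with Lemma \ref{lem:equator}. Inside $rD$ we reflect by $\pi_u$ and use the second assertion of Lemma \ref{lem:inner}. For every $u$ this yields
$$\int_{A\setminus\pi_uA}W\,d\lambda\leq\frac5{\beta^2}\big(\Gamma(A)-\Gamma(S_uA)\big)+C(d,R)\sqrt\beta\ \Gamma(A).$$
Choose $\beta$ such that $C(d,R)\sqrt\beta\leq h(\nu)/2$. Since $\Gamma(A)-\Gamma(S_uA)=\Ex(A)-\Ex(S_uA)$ and $\Gamma(A)\geq\Ex(A)$, we obtain (ii) with $q=1-\beta^2h(\nu)/10$.

Assume (ii), and let $f$ be a smooth function on $\Sp$ with mean zero. For small $t>0$, the relation $v_{A_t}=1+tf$ defines a convex body $A_t\subset RD$ of volume $1$. For a convex body $B$ of volume $1$ close to $D$,
$$\Ex(B)=\int_{\Sp}\int_1^{v_B}(w^{2/d}-1)\,dw\,d\sigma\sim\frac1d\|v_B-1\|_2^2\qquad\text{as }\|v_B-1\|_\infty\to0 .$$
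We have $|v_{S_uA_t}-1|\leq t\|f\|_\infty$. For $\theta\notin u^\perp$, the line $\theta+\R u$ crosses $\Sp$ transversally at $\theta$ and $\pi_u\theta$, and the implicit function theorem gives
$$v_{S_uA_t}(\theta)=1+\tfrac t2\big(f(\theta)+f(\pi_u\theta)\big)+o(t).$$
By dominated convergence, (ii) implies $\E\,\|\frac12(f+f\circ\pi_U)\|_2^2\leq q\|f\|_2^2$. By density this extends to $f=\one_E-\sigma(E)$, for which it reads
$$\tfrac12\,\E\,\sigma(E\setminus\pi_UE)\geq(1-q)\,\sigma(E)(1-\sigma(E)).$$
Hence $h(\nu)\geq1-q$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:nonsing}]
Let $m=m(\nu)>0$ and $0<\sigma(E)\leq1/2$. The function $\Omega(\gamma)=\sigma(E\setminus\gamma E)$ is continuous and subadditive on $O(d)$; a similar subadditivity is exploited in \cite{FS}. Put $a=\int\Omega(\pi_u)\,d\nu$. The closed set $Z=\{u:\Omega(\pi_u)\leq2a/m\}$ satisfies $\nu(Z^c)\leq m/2$, hence $\sigma(Z)\geq m/2$.

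Fix $w\in\Sp$. By polar coordinates around $w$, some great circle through $w$ meets $Z$ in a set of normalized length at least $c(d)m$. If the directions of this circle are labelled by their angles, then $\pi_{\phi_1}\pi_{\phi_2}\pi_{\phi_3}=\pi_{\phi_1-\phi_2+\phi_3}$. Nonempty closed subsets of the circle satisfy $|Z_1+Z_2|\geq\min(1,|Z_1|+|Z_2|)$ for the normalized length \cite{Kn}. It follows that $\pi_w$ is a product of at most $C(d)/m$ reflections with directions in $Z$.

Every element of $O(d)$ is a product of at most $d$ reflections, so $\Omega\leq C(d)\,a/m^2$ on $O(d)$. The Haar mean of $\Omega$ is $\sigma(E)(1-\sigma(E))\geq\sigma(E)/2$, and the lemma follows.
\end{proof}

\section{Open questions}\label{sect:open}

Remark \ref{rem:opt} treats the two factors of $d\log(1/\eps)$ separately. We do not know whether their product is needed when $d\to\infty$ and $\eps\to0$ together and the directions are adapted to the body.

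Theorem \ref{thm:uniform} determines the almost sure exponent up to an absolute factor. Are the translates of the ball the slowest convex bodies in the Hausdorff distance?

Our proof of Theorem \ref{thm:general} uses convexity. Does its Nikod\'ym version hold for all bounded Borel sets? And which rates occur for laws without a spectral gap?

\appendix
\section{Appendix: comparison of distances}

\begin{lem}\label{lem:metrics}
Let $A$ be a Borel set with $\lambda(A)=1$.
\begin{itemize}
\item[(i)] $d_N(A,D)^2\leq4d\,\Ex(A)$.
\item[(ii)] If $A\subset RD$ is a convex body, then $d_H(A,D)\leq2R\,d_N(A,D)^{1/d}$.
\item[(iii)] If $A$ is a convex body and $d_N(A,D)\leq1/2$, then $A\supset(4\sqrt d)^{-1}D$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\delta=\lambda(D\setminus A)=d_N(A,D)/2$.

(i) Among subsets of $D$ of measure $\delta$, the outer shell minimizes the integral of $1-|x|^2$. Hence $\Ex(A)\geq\int_{1-\delta}^1(1-w^{2/d})\,dw\geq\delta^2/d$.

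(ii) Suppose that $x\in A$ is at distance $t>0$ from $D$. The set $x+\frac t{2R}(A-x)$ lies in $A$, misses the interior of $D$, and has measure $(t/2R)^d$. The same argument applies with $A$ and $D$ exchanged.

(iii) If $x\notin A$, then $A$ misses a half-space $\{\langle\cdot,e\rangle\geq|x|\}$ with $e\in\Sp$. Thus $\frac14\geq\delta\geq\frac12-|x|\,\kappa_{d-1}/\kappa_d$. Since $\kappa_{d-1}/\kappa_d<\sqrt d$, we get $|x|>1/(4\sqrt d)$.
\end{proof}

\end{document}
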